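\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\g{\gamma}
\def\l{\lambda}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\dd{\hat d}
\def\NF{\mathrm{NF}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\title{Conjugacy problem in groups of 3-manifolds in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pr\'eaux has shown that the conjugacy problem is solvable in the group of any compact 3-manifold, orientable or not. We prove that it is solvable in linear time on a multitape Turing machine. A conjugating element can also be written down in linear time, unless the group contains the Heisenberg group, in which case this is impossible.
\end{abstract}

\maketitle

\section*{Introduction}

Dehn's word and conjugacy problems in the group of a manifold ask whether a loop is contractible and whether two loops are freely homotopic. In dimension 3 the second problem was solved by Pr\'eaux for geometrizable manifolds, first in the orientable case \cite{P1} and then in the non-orientable one \cite{P2}. By Perelman's theorem this covers all compact 3-manifolds (cf. \cite{AFW}). In the orientable case another solution comes from conjugacy separability, due to Hamilton, Wilton and Zalesskii \cite{HWZ}. We are concerned here with the running time.

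For the word problem, the best general bound that we know of is $O(n\log^3 n)$, due to Sisto and Zbinden \cite{SZ}, who obtain $O(n\log n)$ for graph manifolds. For the conjugacy problem we know of no earlier polynomial bound valid for all 3-manifolds. Linear time solutions on random access machines were given by Epstein and Holt for hyperbolic groups \cite{EH}, and by Crisp, Godelle and Wiest for right-angled Artin groups and certain of their subgroups \cite{CGW}. For groups hyperbolic relative to abelian subgroups, Antol\'\i n and Ciobanu have a cubic bound \cite{AC}; see also Bumagin \cite{Bu}.

A related question is the length of a shortest conjugating element (cf. the survey \cite{BRS}). Behrstock and Dru\c tu bound it quadratically in groups of prime 3-manifolds, and linearly for Morse elements \cite{BD}. Linear bounds are also known for lattices in $Sol$ \cite{Sa}, and for elements of infinite order in virtually compact special groups \cite{AB}.

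In this work 3-manifolds are compact and connected. They may be non-orientable, reducible, or have boundary. An algorithm is a deterministic multitape Turing machine. The group is fixed, its elements are given as words on a finite generating set, and $n$ is the total length of the input. The choice of generators does not affect the results. The machine and the constants depend on the group, and we make no claim about this dependence.

\section{Statement of the results}

Our main result is the following.

\begin{thm}\label{main}
Let $G$ be the fundamental group of a 3-manifold, or a group containing the fundamental group of a closed 3-manifold with finite index. Then the conjugacy problem in $G$ is solvable in time $O(n)$.

When the two elements are conjugate, a word representing a conjugating element can be produced in time $O(n^2)$, and in time $O(n)$ if $G$ does not contain the integral Heisenberg group.
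\end{thm}

The bound $O(n)$ is optimal for $G\neq1$, since the input has to be read. Topologically, free homotopy of edge loops in a fixed triangulated 3-manifold is decided in linear time. In particular so is the word problem. The bounds on the search for a conjugating element are optimal too:

\begin{thm}\label{length}
Let $G$ be as above. Let $\mathrm{CL}(n)$ be the least integer such that any two conjugate elements of length at most $n$ are conjugate by an element of length at most $\mathrm{CL}(n)$. If $G$ contains the Heisenberg group then $\mathrm{CL}(n)\asymp n^2$. Otherwise $\mathrm{CL}(n)=O(n)$.
\end{thm}

The results of \cite{P2} on boundary subgroups improve in the same way.

\begin{thm}\label{boundary}
Let $M$ be a 3-manifold, $F\subset\partial M$ a compact connected surface, and $H$ the image of $\pi_1(F)$ in $\pi_1(M)$. One can decide in linear time whether an element of $\pi_1(M)$ lies in $H$, and whether it is conjugate into $H$.
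\end{thm}

One step of the proof is of independent interest.

\begin{thm}\label{relhyp}
In a finitely generated group which is hyperbolic relative to virtually abelian subgroups, one can decide conjugacy and find conjugating elements in linear time.
\end{thm}

Sections 2 to 4 deal with the geometric pieces, and \S5 with their assembly. The estimate which keeps the assembly linear is in lemma \ref{reduce}.

\section{Some linear time results in finite extensions}

As in \cite{P2} we write $v^h=hvh^{-1}$, and $Z_G(v)$ is the centralizer of $v$ in $G$.

Integers are stored in unary unless otherwise stated, so that adding $\pm1$ and comparing with $0$ take bounded time. A tape may be replaced by two stacks, and several heads may be allowed on a tape, at the cost of a constant factor \cite{FMR}. The occurrences of one string in another can be found in linear time \cite{GS}. By searching for $W$ in $W'W'$ and in $WW$, one therefore finds in linear time whether $W$ is a cyclic permutation of $W'$, by which prefix, and the primitive root of $W$. Any finite table which depends only on the group is built into the machine.

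Call a finitely generated group $G$ {\sl fast} if it has the following four properties.
\begin{itemize}
\item[(W)] The word problem is solvable {\sl on-line} in linear time. That is, a machine reads a word letter by letter, tells after each letter whether the prefix read is trivial, and spends time $O(n)$ on the first $n$ letters.
\item[(N)] One can compute from a word, in linear time, a string called its {\sl name}, such that two words have the same name exactly when they are equal in $G$.
\item[(C)] The conclusions of theorem \ref{main} hold in $G$.
\item[(F)] $G$ has finitely many conjugacy classes of elements of finite order.
\end{itemize}
Given (W), a proposed conjugating element of length $O(n)$ can be checked in linear time. So for (C) it is enough to compute in linear time a bounded list of words which contains a conjugating element whenever there is one.

The next lemma is a variant of lemmas 2.1 and 2.2 of the preprint \cite{P2}.

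\begin{lem}\label{index}
Let $H$ be a normal subgroup of finite index $m$ in $G$.
\begin{itemize}
\item[(i)] If $H$ has {\rm(W)} and {\rm(N)}, so does $G$.
\item[(ii)] Elements $u,v\in G$ are conjugate if and only if $u$ is conjugate by an element of $H$ to some $v^c$, where $c$ runs over a set of coset representatives.
\item[(iii)] Suppose that $v^m\neq1$, that $Z_H(v^m)$ is infinite cyclic, and that $u^m=(v^m)^h$ with $h\in H$. Then $u$ and $v$ are conjugate by an element of $H$ if and only if $u=v^h$.
\end{itemize}
\end{lem}

\begin{proof}
Schreier rewriting transforms a word on-line, in bounded time per letter, into a word on generators of $H$ followed by a coset representative. This gives (i), and (ii) is clear. In (iii), any conjugating element in $H$ lies in $hZ_H(v^m)$. Now $v$ normalizes $Z_H(v^m)\cong\Z$ and fixes its non-trivial element $v^m$, so $v$ centralizes it.
\end{proof}

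\begin{lem}\label{nil}
Finitely generated virtually abelian groups are fast, and so are groups containing the Heisenberg group with finite index.
\end{lem}

\begin{proof}
Take a torsion-free nilpotent normal subgroup $H$ of finite index. Let $Z=1$ in the first case, and let $Z\cong\Z$ be the centre of $H$ in the second. Then $H/Z$ is free abelian. Property (F) holds in all virtually polycyclic groups \cite{Seg}. Property (W) holds because nilpotent groups have real-time word problem \cite{HR}.

To compute the Mal'cev coordinates of a word of $H$ in binary, multiply neighbouring letters in pairs, then neighbouring results in pairs, and so on. Round $j$ handles $\lceil n/2^j\rceil$ tuples of integers with $O(j)$ digits. The total time is $O(\sum_j nj^2/2^j)=O(n)$, which gives (N).

For (C) we look for $h\in H$ with $[h,v]:=hvh^{-1}v^{-1}=uv^{-1}$, and may assume $uv^{-1}\in H$. Modulo $Z$ this is the linear system $(1-B)h=uv^{-1}$, where the action $B$ of $v$ on $H/Z$ is one of finitely many matrices. The Smith form of $1-B$ tells whether there is a solution, and gives one of size $O(n)$. This settles the case $Z=1$.

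Otherwise, conjugate $v$ by this solution, so that $uv^{-1}\in Z$. Then $h$ must lie in the preimage $C\le H$ of $\ker(1-B)$, and $h\mapsto[h,v]$ is a homomorphism $C\to Z$. Evaluating it on fixed generators of $C$ gives a single linear equation over $\Z$, whose coefficients and right-hand side are $O(n^2)$. Euclid's algorithm solves it in time polynomial in $\log n$. If there is a solution, there is one of size $O(n^2)$: choose an unknown whose coefficient has largest absolute value, and reduce the other unknowns modulo that coefficient.
\end{proof}

\section{Checking for conjugacy in relatively hyperbolic groups}

In this section $G$ is generated by a finite symmetric set $X\not\ni1$, and is hyperbolic relative to a finite, possibly empty, family of virtually abelian subgroups $P_i$. We write $|g|$ for the length of $g$ on $X$. A {\sl relative word} is a word on the alphabet $X\sqcup\bigsqcup_i(P_i\setminus1)$. Its {\sl length} is its number of letters, and its {\sl size} is the sum of $|a|$ over its letters $a$.

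The Cayley graph $\G$ of $G$ on this alphabet is hyperbolic. Its metric is denoted by $\dd$, and paths and geodesics are taken in $\G$. Two edges are {\sl connected} if they are labelled in the same $P_i$ and lie in the same left coset of $P_i$. A path is {\sl tight} if no two of its edges are connected. Geodesics are tight.

We use the following facts, all found in Osin's memoir \cite{Os}.
\begin{itemize}
\item[(a)] The $P_i$ are finitely generated and undistorted, and $P_i\cap P_j^g$ is finite unless $i=j$ and $g\in P_i$.
\item[(b)] In a closed path of length $\ell$, an edge which is connected to no other edge has a label $a$ with $|a|=O(\ell)$.
\item[(c)] For all $\l,c$ there is $\e$ such that, for any two tight $(\l,c)$-quasi-geodesics with the same ends, each vertex of one is within $X$-distance $\e$ of a vertex of the other, and each edge of one whose label has $|a|>\e$ is connected to an edge of the other.
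\item[(d)] There is $\rho$ with the following property. If the corresponding ends of two geodesics are at $\dd$-distance at most $R$, then each vertex of the first at $\dd$-distance more than $R+\rho$ from its ends is within $X$-distance $\rho$ of a vertex of the second. (Apply twice the thinness of geodesic triangles for the $X$-distance, \cite[theorem 3.26]{Os}.)
\item[(e)] Among the elements which are not conjugate into any $P_i$, those of finite order form finitely many conjugacy classes, and the others have quasi-geodesic orbits in $\G$.
\end{itemize}

The membership statement in the next lemma is due to Ciobanu, Holt and Rees \cite{CHR}. We also need the relative word.

\begin{lem}\label{online}
There are $\l,c$ and an on-line linear time algorithm which maintains a tight $(\l,c)$-quasi-geodesic relative word, of size $O(n)$, representing the prefix read. After each letter it tells whether this prefix is trivial and whether it lies in $P_i$. In the latter case the relative word has length at most one.
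\end{lem}

\begin{proof}
By hyperbolicity there are $\l,c$ and $k\geq\l+c$ such that in a $k$-local geodesic every subpath with ends at distance $r$ has length at most $\l r+c$ \cite[III.H.1.13]{BH}. A subpath with ends at distance at most $1$ is then geodesic. Hence $k$-local geodesics are tight and have the last property in the statement. It suffices to maintain one.

Call a letter $a$ {\sl long} if $|a|>D$ and {\sl short} otherwise. Here $D\geq1$ exceeds the bound in (b) for $\ell\le2k$, and the lengths of the elements of $P_i\cap P_j$ for $i\neq j$. We use two kinds of rules, in which $s$ is a word of at most $k$ short letters.
\begin{itemize}
\item[(R1)] Let each of $P,P'$ be some $P_i$ or the trivial group. If $s=ps'q$ in $G$ with $p\in P$, $q\in P'$ and $s'$ a relative word of smaller length than $s$, fix one such factorization. Replace $asb$ by $(ap)s'(qb)$, where $a$ is any long letter of $P$ and $b$ any long letter of $P'$. The letter $a$ is absent if $P=1$, and $b$ is absent if $P'=1$.
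\item[(R2)] If $a,b$ are long letters of $P_i$ and $s$ represents an element of $P_i$, replace $asb$ by a single letter.
\end{itemize}
Letters equal to $1$ are erased. The rules form a finite table, and each of them lowers the length.

{\sl A word to which no rule applies is a $k$-local geodesic.} Otherwise it contains a non-geodesic subword $w=a_1\cdots a_r$, with $2\le r\le k$, all of whose proper subwords are geodesic. Let $x_0,\dots,x_r$ be its vertices, and $w'$ a geodesic with the same ends. The only edges of $w$ which can be connected to each other are $a_1$ and $a_r$.

Suppose $a_i$ is long, with $1<i<r$. By (b) it is connected to an edge of $w'$, going from $y$ to $y'$ say. Then $\dd(x_0,y)\geq\dd(x_0,x_i)-1=i-1$ and $\dd(y',x_r)\geq\dd(x_{i-1},x_r)-1=r-i$. So $w'$ has length at least $r$, which is absurd. Thus $w=asb$, where $s$ consists of short letters and each of $a,b$ is long or absent.

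If $a_1$ and $a_r$ are connected, then (R2) applies when both are long, and (R1) applies otherwise. If they are not connected, then by (b) the letter $a$, if present, is connected to an edge of $w'$, necessarily the first. Likewise $b$, if present, is connected to the last edge of $w'$. These edges are distinct when both letters are present. The rest $s'$ of $w'$ is shorter than $s$, so (R1) applies. This proves the claim.

{\sl Implementation.} Keep the word in two parts, stored on stacks with their tops facing each other: a left part to which no rule applies, and a right part still to be examined. A letter of $P_i$ is stored as a vector in a fixed free abelian normal subgroup of finite index, with one stack per coordinate, together with a coset representative on the side facing the other part. A tag tells whether it is long. In bounded time we can multiply a top letter on that side by a fixed element, and update its tag.

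A new input letter is put in the right part. While the right part is non-empty, let $z$ be its first letter, and check in bounded time whether a rule applies to a subword ending with $z$. If not, move $z$ to the left part, in time $O(|z|)$. For (R1), modify $a$ and $b$ in place, erase $s$, and put $s'$ in the right part; this takes bounded time. For (R2), multiply $a$ by $sb$ in place, in time $O(|b|)$. In both cases, if the modified $a$ is short, move it to the right part. The rules see a long letter only through the subgroup $P_i$ it belongs to, so still no rule applies to the left part.

At most $n$ rules are applied, and each adds $O(1)$ to the size of the right part. Every other cost is proportional to a decrease of this size. The total time is therefore $O(n)$.
\end{proof}

Order the letters by the shortlex order of the strings which encode them. The {\sl normal form} $\NF(g)$ is the lexicographically least geodesic relative word for $g$. Subwords of normal forms are normal forms.

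\begin{lem}\label{nf}
One can compute $\NF(g)$ in linear time. In particular it has size $O(n)$.
\end{lem}

\begin{proof}
Let $a_1\cdots a_r$ be the word given by lemma \ref{online}, with vertices $x_0,\dots,x_r$, and let $\e$ be given by (c). Form a graph $\Lambda$ whose vertices are the pairs $(i,b)$ with $0\le i\le r$ and $|b|\le\e$. It has an edge labelled $a$ from $(i,b)$ to $(j,b')$ whenever $x_iba=x_jb'$. Such an edge forces $|i-j|\le\kappa$ for a constant $\kappa$.

Apply lemma \ref{online} to the words $b^{-1}a_{i+1}\cdots a_jb'$ with $0\le j-i\le\kappa$. This writes $\Lambda$ on a tape in time $O(n)$, as a sequence of blocks, the $i$-th block listing the edges which leave the vertices $(i,\cdot)$.

Let $\Delta$ be the distance in $\Lambda$ to $(r,1)$. Vertices whose indices differ by at most $\kappa$ are at distance at most $2\e+\kappa$. For $j>i$, a path from $(i,b)$ to $(r,1)$ visits an index in $[j,j+\kappa]$. Hence
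$$\Delta(i,b)\geq\Delta(j,b')+(j-i)/\kappa-2\e-\kappa .$$
So each level set of $\Delta$ lies in a bounded number of consecutive blocks, and each block meets a bounded number of levels. A breadth-first search from $(r,1)$ therefore scans each block a bounded number of times. It marks every vertex with $\Delta$ modulo $3$ in time $O(n)$.

Now start from $(0,1)$ and always follow an edge with least label among those which lower $\Delta$. This again takes time $O(n)$. By (c) every geodesic from $1$ to $g$ lifts to $\Lambda$, and vertices of $\Lambda$ representing the same element have the same outgoing edges. So the word we read is $\NF(g)$.
\end{proof}

\begin{lem}\label{double}
Let each of $P,P'$ be some $P_i$ or the trivial group. Let $g\in G$, with $g\notin P$ if $P=P'$. One can compute in linear time a factorization $g=adb$, with $a\in P$ and $b\in P'$, in which $d$ depends only on $P$, $P'$ and the double coset $PgP'$.
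\end{lem}

\begin{proof}
Let $d$ be the element of $PgP'$ whose normal form has least length, and is lexicographically least among those. On a geodesic from $1$ to $g$, take the last vertex in $P$, and from there on the first vertex in $gP'$. The subpath between them represents an element $g_0\in PgP'$, and has no edge in $P$ or in $gP'$.

Write $g_0=adb$. Since $\dd(1,d)$ is minimal, the path $a\,\NF(d)\,b$, with trivial letters omitted, is a tight $(1,2)$-quasi-geodesic. By (c), $|a|$ and $|b|$ are bounded. So $d$ is found by comparing a bounded number of normal forms $\NF(a^{-1}g_0b^{-1})$.
\end{proof}

\begin{lem}\label{parabolic}
One can decide in linear time whether $u$ is conjugate into some $P_i$, and if so find a conjugating element.
\end{lem}

\begin{proof}
Suppose $p=y^{-1}uy\neq1$ lies in a member $P$ of the family, and choose $(y,P)$ with $s=\dd(1,y)$ minimal. We show that $y$ is at bounded $X$-distance from a vertex of $\NF(u)$ lying at a bounded number of edges from the middle. This leaves a bounded list of candidates, which we test with lemma \ref{online}.

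Let $\alpha$ be a geodesic with vertices $1=y_0,\dots,y_s=y$. Let $\omega$ be the path from $1$ to $u$ made of $\alpha$, the edge labelled $p$, and $u\alpha$ reversed. By minimality $\dd(y_j,yP)=s-j$. Since $u$ preserves $yP$, also $\dd(uy_j,yP)=s-j$.

The path $\omega$ is tight. Indeed, by minimality its middle edge is connected to no other edge. If the $j$-th edge of $\alpha$ is labelled in $P'$, its coset $y_{j-1}P'$ is at distance exactly $s-j$ from $yP$. So the only edge of $u\alpha$ to which it could be connected is its own translate. That would give $y_{j-1}^{-1}uy_{j-1}\in P'$, against minimality.

Next we bound $t=s-\dd(1,u)/2$. By hyperbolicity there is a constant $\delta$ with $\dd(y_j,uy_j)\le\delta$ for $s-t\le j\le s$. In this paragraph $j$ ranges over $[s-t,s]$, with a bounded number of values removed at each end. Consider the closed path made of the part of $\alpha$ from $y_{j-\delta-3}$ to $y_{j+\delta+2}$, its translate by $u$, and two geodesics of length at most $\delta$. The $j$-th edge of $\alpha$ is connected to no other edge of this path, so by (b) its label has bounded $X$-length. By (d), $y_j$ is within $X$-distance $\rho$ of some $uy_{j'}$, and comparing distances to $yP$ gives $|j-j'|\le\rho$. Hence $|y_j^{-1}uy_j|$ is bounded. But these elements are pairwise distinct: an equality for $j_1<j_2$ would allow us to replace $y$ by $y_{j_1}y_{j_2}^{-1}y$, which is nearer to $1$. So $t$ is bounded.

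As $\omega$ has length $\dd(1,u)+2t+1$, it is a tight quasi-geodesic with uniform constants. By (c), $y$ is at bounded $X$-distance from a vertex of $\NF(u)$. The index of this vertex is $s+O(1)=\dd(1,u)/2+O(1)$.
\end{proof}

The last part of the next proof follows the plan of Epstein and Holt \cite{EH}, including the counting argument which they attribute to Delzant.

\begin{lem}\label{rhfast}
The group $G$ is fast, with conjugating elements found in linear time. In particular theorem \ref{relhyp} holds.
\end{lem}

\begin{proof}
Lemmas \ref{online} and \ref{nf} give (W) and (N). Finite subgroups may be added to the family $(P_i)$, so by (e) we can assume that every element of finite order is conjugate into some $P_i$. This gives (F).

Apply lemma \ref{parabolic} to $u$ and $v$, which we may suppose non-trivial. If exactly one of them is conjugate into the family, they are not conjugate. If both are, we can assume $u\in P_i$ and $v\in P_j$. If $u$ has infinite order, then by (a) they are conjugate exactly when $i=j$ and they are conjugate in $P_i$, and lemma \ref{nil} applies. If both have finite order, lemma \ref{nil} conjugates them into a fixed finite set, and a table concludes. There remains the case where $u$ and $v$ have quasi-geodesic orbits.

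Call {\sl axis} of $v$ a bi-infinite path whose finite subpaths are labelled by normal forms, which is at finite Hausdorff distance from $\langle v\rangle$, and which is oriented like $(v^i)_{i\in\Z}$.

{\sl Axes exist.} Let $\g_N$ be the path from $v^{-N}$ to $v^N$ labelled by a normal form. Its Hausdorff distance to $\{v^i:|i|\le N\}$ is bounded independently of $N$. Fix a $\dd$-ball and take $N_0$ large. By (d), the vertices in this ball of all the $\g_N$, $N\geq N_0$, are within $X$-distance $\rho$ of $\g_{N_0}$, so they lie in a finite set. Hence a subsequence of $(\g_N)$ converges to an axis.

{\sl There are at most $\mu$ axes, where $\mu=\#\{b:|b|\le\rho\}^2$.} By (d), each axis passes within $X$-distance $\rho$ of every vertex of any other. Given $\mu+1$ axes and two distant vertices $p,q$ on one of them, two of the axes share a vertex near $p$ and a vertex near $q$. They then coincide in between. Letting $p$ and $q$ go to the two ends shows that two of the axes are equal.

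Put $J_0=\mu!$ and $J=\ell_0J_0$, with $\ell_0$ a large constant. Then $g=v^J$ translates each axis $\g$ along itself by at least $\ell_0$. We draw two consequences.

First, let $p$ be a vertex of $\g$ nearest to $1$. By hyperbolicity the path $\NF(g)$ passes uniformly near $p$ and $gp$, and $\dd(1,p)=\dd(g,gp)$. For $\ell_0$ large, (d) shows that a middle vertex of $\NF(g)$ is within $X$-distance $\rho$ of $\g$. So we can compute a bounded list of elements which contains a vertex of every axis.

Second, $Z_G(g)$ permutes the axes. The kernel of this action acts freely by translations on $\g$, so it is infinite cyclic. It is normal and contains $g$, so it is central in $Z_G(g)$. Therefore $r^{J_0}$ commutes with $v$ for every $r\in Z_G(g)$.

Suppose now that $u=v^h$, so that $h\g$ is an axis of $u$. Take $y\in\g$ and $y'\in h\g$ in the lists for $v$ and $u$. The words
$$W=\NF(y^{-1}v^Jy),\qquad W'=\NF(y'^{-1}u^Jy')$$
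label periods of $\g$ and of $h\g$, so they are cyclic permutations of each other. Multiplying $h$ on the right by a power of $g$, we can assume that $hy$ comes after $y'$ on $h\g$. Then $hy=y'S$, for a word $S$ such that $W'W'\cdots=SWW\cdots$. Thus $S=S_0R^j$, where $S_0$ is the shortest such word and $R$ is the primitive root of $W$. That is,
$$h=y'S_0y^{-1}r^j,\qquad\text{where } r=yRy^{-1}\in Z_G(g).$$
By the second consequence we may reduce $j$ modulo $J_0$. Letting $y$, $y'$ and $0\le j<J_0$ vary gives a bounded list of candidates, computed in linear time.
\end{proof}

We end this section with an estimate needed in \S5. Suppose that the $P_i$ are abelian. For a relative word $w$, read from $1$, and a coset $C$ of $P_i$, let $\sigma_w(C)\in P_i$ be the sum of the labels of the $P_i$-edges of $w$ which lie in $C$.

\begin{lem}\label{flux}
If $w$ has length $\ell$ and represents $1$, then $\sum_C|\sigma_w(C)|=O(\ell)$, the sum being over all cosets of all the $P_i$.
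\end{lem}

\begin{proof}
The function $\sigma_w$ depends only on the image of $w$ in the free product $F$ of the $P_i$ and the free group on $X$. On the kernel of $F\to G$, the map $w\mapsto\sigma_w$ is additive, and $\sigma_{xwx^{-1}}(xC)=\sigma_w(C)$. By the definition of relative hyperbolicity in \cite{Os}, $w$ is in $F$ a product of $O(\ell)$ conjugates of elements of a fixed finite subset of this kernel.
\end{proof}

\section{Checking for conjugacy in groups of Seifert and $Sol$ manifolds}

\begin{lem}\label{seifert}
A group $G$ with an infinite cyclic normal subgroup $\langle f\rangle$ such that $G/\langle f\rangle$ is hyperbolic is fast.
\end{lem}

\begin{proof}
Let $G_0=Z_G(f)$, of index at most $2$, and let $Q=G_0/\langle f\rangle$. Generate $G_0$ by $f$ and lifts of generators of $Q$. Run lemma \ref{online} in $Q$ with the empty family. Each rule changes the lifted word by a fixed power of $f$, which we record in a counter, as in \cite[proposition 3.2]{SZ}. This gives (W), and computes the exponent $k=O(n)$ of any word equal to $f^k$. An element is named by the normal form of its image in $Q$, together with the power of $f$ by which it differs from the lift of that normal form. This gives (N).

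If $v\notin G_0$ then $v^{f^k}=f^{2k}v$. So $u$ and $v$ are conjugate exactly when their images in the hyperbolic group $G/\langle f^2\rangle$ are. A conjugating element found there by lemma \ref{rhfast} is corrected by a power of $f$ with exponent $O(n)$.

If $v\in G_0$, it suffices by lemma \ref{index} to decide conjugacy in $G_0$. Let $C$ be the preimage of the centralizer of $v$ in $Q$. The map $h\mapsto[h,v]$ is a homomorphism $C\to\langle f\rangle$, and we claim that it is trivial. If $v$ has finite order $m$ in $Q$, then $[h,v]^m=[h,v^m]=1$. Otherwise the homomorphism vanishes on $\langle v,f\rangle$, which has finite index in $C$. This proves the claim. So it suffices to test a lift of any one conjugating element found in $Q$.

Finally, two elements of finite order are conjugate as soon as their images are, in $Q$ or in $G/\langle f^2\rangle$ according to the case. This gives (F).
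\end{proof}

In a lattice of $Sol$ the coordinates of a word may have about $n$ digits. We avoid computing them by working in the base of an eigenvalue. Normalization by finite automata in such bases is a classical idea (cf. \cite{Fr}).

\begin{lem}\label{automaton}
Fix a non-deterministic finite automaton reading pairs of words of equal length, on ordered alphabets. Given $w$, one can find in linear time the lexicographically least $w'$, if there is one, such that $(w,w')$ is accepted.
\end{lem}

\begin{proof}
From right to left, mark each position with the set of states from which the rest of $w$ can be accepted with some second word. From left to right, keep the set of states reached, and choose at each step the least letter for which the new set meets the marked one.
\end{proof}

\begin{lem}\label{sol}
A group $G$ containing the group of a closed $Sol$ manifold with finite index is fast.
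\end{lem}

\begin{proof}
There is a normal subgroup $H=L\rtimes\langle t\rangle$ of finite index $m$, where $L=\Z^2$ and $tyt^{-1}=Ay$, with $\det A=1$ and $\tau=\operatorname{tr}A\geq5$. The subgroup $L$ is characteristic in $H$, hence normal in $G$. Let $\l>\tau-1$ be the larger eigenvalue of $A$. Property (F) holds since $G$ is virtually polycyclic.

\smallskip
{\sl Step 1: counters, and property} (W). A {\sl counter} is a tape of digits $p_i\in[2-\tau,\tau-2]$, almost all zero. It stands for $\sum p_ix^i$ modulo the relation $\tau x^i=x^{i-1}+x^{i+1}$, which holds for $x=\l$ and for $x=A$. Its {\sl weight} is $\sum|p_i|$.

To add $1$ at a position where the digit is $\tau-2$, let $I$ be the maximal interval around this position on which all digits equal $\tau-2$. Add $1$, and then perform a {\sl carry}: for each $j\in I$, subtract $\tau$ from $p_j$ and add $1$ to $p_{j-1}$ and $p_{j+1}$. Subtraction is symmetric. After the carry all digits are in range. The carry takes time $O(\#I)$, and extends the support by at most one position on each side. It lowers the weight by at least $3+(\#I-1)-2=\#I$. So the carries caused by $n$ additions of $\pm1$ cost $O(n)$ in total.

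Since $(\tau-2)/(\l-1)<1$, a counter whose highest non-zero digit is at position $b$ satisfies
\begin{equation}\label{top}
\Big|\sum p_i\l^i\Big|\asymp\l^b .
\end{equation}
Fix an injective homomorphism $\theta:L\to\Z[\l]$ with $\theta(Ay)=\l\theta(y)$. While reading a word with current value $yt^k$, keep $\theta(y)$ in a counter whose head is at position $k$. Keep also $k$ and the number of non-zero digits. By \eqref{top}, the word is trivial exactly when both these integers vanish. This is (W).

\smallskip
{\sl Step 2: expansions, and property} (N). Let $D\subset L$ be the set of vectors with coordinates in $[2-\tau,\tau-2]$. Use one counter for each basis vector of $L$, with $x=A$. From a word for $yt^k$ we get in linear time an {\sl expansion} $y=\sum A^iz_i$, with $z_i\in D$ and $|i|=O(n)$. Conversely such a sum, with bounded $z_i$, is spelled by a word of length $O(n)$. For a word $w=z_0\cdots z_{k-1}$ on $D$, put $[w]=z_0tz_1t\cdots z_{k-1}t\in H$.

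Say that a sequence $(q_i)$ in $L$ {\sl links} $(z_i)$ to $(z'_i)$ if
$$z'_i-z_i=q_i-Aq_{i+1}\quad\text{for all } i.$$
For words of length $k$, one has $[w']=q_0[w]q_k^{-1}$ exactly when some $q_0,\dots,q_k$ with these end terms links $w$ to $w'$. Summing geometric series on the two eigenlines of $A$ shows that a bounded bi-infinite sequence satisfies $\sup\|q_i\|\le C\sup\|q_i-Aq_{i+1}\|$, for a constant $C$. Hence a bounded link between two sequences of $D^\Z$ is unique, and takes its values in a fixed finite set $Q$. In particular two expansions of the same $y$ have a finitely supported link with values in $Q$.

Write an expansion supported in $[-N,N-1]$ as the word $(z_{-N},z_{N-1})\cdots(z_{-1},z_0)$ on $D^2$, ordered with $(0,0)$ as least letter. An automaton with states $Q^2$ recognizes the pairs of such words having the same value. Compute the least word of value $y$ by lemma \ref{automaton}, and erase its initial zeros. The result does not depend on $N$. Together with $k$ it names $yt^k$.

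We shall also need to divide by $m$. Let $y=\sum_{i=a}^bA^iz_i$. Put $r_a=0$, and let $r_{i+1}$ be the representative of $A^{-1}(z_i+r_i)$ modulo $mL$ with coordinates in $[0,m)$. The vectors $z_i+r_i-Ar_{i+1}$ are bounded and divisible by $m$, and
$$\sum_{i=a}^b A^i(z_i+r_i-Ar_{i+1})=y-A^{b+1}r_{b+1}.$$
So $y\in mL$ exactly when $r_{b+1}=0$, and we then get a word for $y/m$ in linear time.

\smallskip
{\sl Step 3: conjugacy in $H$ of $u,v\in H\setminus L$.} We may assume that both have the same exponent $k>0$ in $t$. We first conjugate $v=yt^k$ to some $[w]$ with $w$ of length $k$.

Keep an interval $[a,b]$ containing the support of the expansion of $y$, and repeat the following while $b-a\geq k$. If $z_b=0$, lower $b$. Otherwise move one unit $\eta$ of $z_b$ to position $b-k$, and carry if necessary, enlarging the interval when needed. Such a move is the conjugation by $A^{b-k}\eta$, and it does not raise the weight. So the carries cost $O(n)$ in total. The interval grows only through carries, and after a bounded number of moves without a carry $b$ decreases. Thus the number of moves and the total variation of $b$ are $O(n)$. With heads at $b$ and $b-k$, the process and the writing of the conjugating word take time $O(n)$. A last conjugation by a power of $t$ gives $v=[w]$. Likewise we get $u=[w']$.

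Call two sequences of $D^\Z$ {\sl equivalent} if they have a bounded link. Call a sequence {\sl straight} if each of its finite subwords $x$ is lexicographically least among the words with value $[x]$. Let $w^\infty$ be the periodic sequence defined by $w$. Its class contains a straight sequence: replace longer and longer central subwords by the least words with the same values, and take a limit, the links having values in $Q$. Two straight sequences of this class whose links from $w^\infty$ agree at $-N$ and at $N$ coincide in between. So the class contains at most $(\#Q)^2$ straight sequences.

The shift by $k$ permutes these sequences. Hence they have period $Jk$, where $J=((\#Q)^2)!$, and by uniqueness so do their links. For each $q\in Q$, compute by lemma \ref{automaton} the least word to which $w^J$ is linked by a sequence in $Q$ beginning and ending with $q$, if there is one. Its value is $(v^J)^q$. The resulting list contains a period of each straight sequence of the class. Do the same for $w'$.

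Suppose $u$ and $v$ are conjugate in $H$. Adjusting the conjugating element by a power of $v$, we see that $u$ is conjugate by an element of $L$ to the value of a cyclic permutation of $w$. So $w'^\infty$ is equivalent to a shift of $w^\infty$, and some word of one list is a cyclic permutation of a word of the other. Conversely, any such coincidence gives in linear time an $h\in H$ with $u^J=(v^J)^h$. The group $Z_H(v^J)$ meets $L$ trivially, so it is infinite cyclic. It contains $v$ and $h^{-1}uh$, hence $u=v^h$.

\smallskip
{\sl Step 4: conjugacy in $G$.} By lemma \ref{index} we look for a conjugating element $xt^j\in H$, with $x\in L$, and we may assume $u\in Hv$. If $v^m\notin L$, step 3 and lemma \ref{index}(iii) conclude. So assume that $v^m$, and hence necessarily $u^m$, lies in $L$.

We first restrict $j$ to a bounded list. Write $v\in Lt^ic$, where $c$ is one of the fixed representatives of $G/H$.
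\begin{itemize}
\item[--] If $c$ inverts $t$ modulo $L$, conjugate $u$ and $v$ by powers of $t$ into $Lc\cup Ltc$. Then $j$ must be $0$.
\item[--] If $c$ commutes with $t$ modulo $L$, the condition $v^m\in L$ determines $i$ from $c$. If $v^m\neq1$, the equation $\theta(u^m)=\l^j\theta(v^m)$ and \eqref{top} give $j=O(n)$ up to a bounded error. If $v^m=1$, then $t$ permutes the finitely many $L$-conjugacy classes of elements of finite order in $Lv$, so $j$ can be taken bounded.
\end{itemize}
In both cases $Lv$ is one of finitely many cosets. So the action $B$ of $v$ on $L$ is one of finitely many matrices, and $B^m=1$.

For each $j$ in the list, replace $v$ by $v^{t^j}$. We need $y=uv^{-1}\in L$, and we must solve $(1-B)x=y$. Let $S=1+B+\dots+B^{m-1}$, and write $m-S=B'(1-B)$ with $B'$ an integer polynomial in $B$. A solution satisfies $mx=B'y+Sx$, where $Sx\in F=\ker(1-B)$. Adding $z\in F$ to $x$ gives another solution and adds $mz$ to $Sx$. So it is enough to test the elements $(B'y+z)/m$, for $z$ in a fixed set of representatives of $F/mF$. A word for $B'y$ is obtained by conjugating with powers of $v$, and the division was done in step 2.
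\end{proof}

\section{Reduction and conjugacy in graphs of groups}

Let $H$ be the fundamental group of a finite graph of groups, with Bass--Serre tree $T$ and base vertex $o$ (cf. \cite{Ser}). Vertex groups are denoted by $H_\nu$. An oriented edge $e$ ending at $\nu$ carries a subgroup $E_e\le H_\nu$, which is identified with the subgroup $E_{\bar e}$ carried by the opposite edge. We consider two types of graphs of groups.

\smallskip
{\sl Type I.} The edge groups are trivial, and the vertex groups have (W) and (N).

{\sl Type II.} Each vertex group is a product $H_\nu=K_\nu\times Z_\nu$, where $Z_\nu$ is trivial or infinite cyclic with generator $f_\nu$. The group $K_\nu$ is finitely generated, torsion-free, and hyperbolic relative to proper non-trivial free abelian subgroups $P_e$, indexed by the edges $e$ ending at $\nu$. Moreover $E_e=P_e\times Z_\nu$. Writing $Z_e$ for this copy of $Z_\nu$ in $E_e$, we require $Z_e\cap Z_{\bar e}=1$.
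\smallskip

In type II we denote by $\pi_e:E_e\to P_e$ the projection, and we write edge groups additively when convenient. We generate $H_\nu$ by generators of its two factors. By fact (a), an element of $H_\nu$ which fixes two edges of $T$ at the vertex $\nu$ lies in $Z_\nu$. Consequently, in both types, a segment of three edges has trivial pointwise stabilizer.

A {\sl path} is a word $g_0e_1g_1\cdots e_rg_r$, where the $e_i$ are consecutive edges and the $g_i$ are words in the corresponding vertex groups. It represents an element of the fundamental groupoid. It is {\sl reduced} if it contains no $eg\bar e$ with $g\in E_e$, and it then describes a geodesic of $T$. Words on generators of $H$ and closed paths at the base vertex are converted into each other by fixed substitutions.

The algorithm below is the obvious one. The difficulty is that an element of an edge group may be rewritten and passed on many times. We show that its size is controlled by the letters read just beyond that edge. This is a combinatorial counterpart of the bounded projections between pieces used by Kapovich and Leeb \cite{KL}.

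\begin{lem}\label{reduce}
In both types, a reduced form of a path can be maintained on-line in linear time. In particular $H$ has {\rm(W)}.
\end{lem}

\begin{proof}
The reduced path $g_0e_1g_1\cdots e_rg_r$ is kept as a stack of {\sl frames}. The $i$-th frame holds $e_i$, the word $g_i$, and a run on $g_i$ of an on-line linear time machine for membership in $E_{e_i}$ (for triviality, if $i=0$). Such machines exist by (W) or by lemma \ref{online}. Their tapes are taken to be stacks. So a run is suspended by pushing a marker on each stack, and resumed after erasing what lies above the markers.

An input letter from a vertex group is fed to the top frame. An input edge $e$ opens a new frame, called a {\sl child} of the top frame $\phi$, unless $e=\bar e_r$ and $g_r\in E_{e_r}$. In that case we {\sl close} $\phi$. That is, we compute the vector $c_\phi\in E_{e_r}$ represented by $g_r$, erase $\phi$, and feed to the frame below a word for $c_\phi$ of length $O(\|c_\phi\|)$.

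The path stays reduced. The time spent on a frame is linear in the number of letters fed to it, plus one. So the first $n$ input letters cost $O(n+\sum\|c_\phi\|)$, the sum being over the frames closed so far. In type I this sum is zero.

In type II, let $\ell_\phi$ be one plus the number of input letters read while $\phi$ is on top. We claim that for each closed frame
\begin{equation}\label{local}
\|c_\phi\|=O\Big(\ell_\phi+\sum_{\psi\text{ child of }\phi}\ell_\psi\Big).
\end{equation}
Since $\sum\ell_\phi\le2n$ and a frame has only one parent, this proves the lemma.

Let $\phi$ be opened by the edge $e$, ending at $\nu$. All its children $\psi$ are closed; let $e_\psi$ be the edge which opened $\psi$. Project to $K_\nu$ the word fed to $\phi$, counting the contribution of each child as the single letter $\pi_{\bar e_\psi}(c_\psi)$. Append the inverse of $\pi_e(c_\phi)$, and omit trivial letters. We get a relative word of length at most $\ell_\phi$ which represents $1$.

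Each child $\psi$ is opened in some coset of $P_{\bar e_\psi}$. Group the children into classes $\kappa$ having the same edge $e_\kappa$ and the same coset, and put $c_\kappa=\sum_{\psi\in\kappa}c_\psi\in E_{e_\kappa}$. No child corresponds to the coset $P_e$ itself, for its opening edge would have closed $\phi$ instead. Lemma \ref{flux} therefore gives
\begin{equation}\label{proj}
\|\pi_e(c_\phi)\|+\sum_\kappa\|\pi_{\bar e_\kappa}(c_\kappa)\|=O(\ell_\phi).
\end{equation}
The first term of \eqref{proj}, applied to each child, gives $\|\pi_{e_\kappa}(c_\kappa)\|=O(\sum_{\psi\in\kappa}\ell_\psi)$. The pair $(\pi_{e_\kappa},\pi_{\bar e_\kappa})$ is injective on $E_{e_\kappa}$, because $Z_{e_\kappa}\cap Z_{\bar e_\kappa}=1$. So $\sum_\kappa\|c_\kappa\|$ is bounded by the right-hand side of \eqref{local}.

Finally, the $P_e$-coordinate of $c_\phi$ is bounded by \eqref{proj}. Its $Z_\nu$-coordinate is the sum of those of the $c_\kappa$ and of the input letters fed to $\phi$. This proves \eqref{local}.
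\end{proof}

Recall that an automorphism $u$ of $T$ is hyperbolic exactly when $d(o,u^2o)>d(o,uo)$. The midpoint of $[o,uo]$ lies on the axis of $u$ in that case, and is fixed by $u$ otherwise. For $u\in H$ all of this can now be computed in linear time.

\begin{lem}\label{code}
In both types, $H$ has {\rm(N)}. Hyperbolic elements of $H$ have infinite cyclic centralizers. For two such elements, one can decide conjugacy and find a conjugating element in linear time.
\end{lem}

\begin{proof}
The centralizer of a hyperbolic element acts by translations on its axis. The action is faithful since long segments have trivial stabilizers, so the centralizer is infinite cyclic.

Conjugate a hyperbolic element by the prefix of its reduced form which leads to a vertex nearest the midpoint. Reduce again, and move the first syllable to the end. We obtain in linear time a cyclically reduced path $e_1g_1\cdots e_rg_r$.

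In type I, replace each $g_i$ by its name. Two elements are then conjugate exactly when the resulting sequences are cyclic permutations of each other. The same replacement in reduced paths gives (N).

Consider type II. Indices are taken modulo $r$, and $\nu_i$ is the end of $e_i$. By lemma \ref{double}, write $g_i=a_id_ib_i$, where $a_i\in E_{e_i}$, $b_i\in E_{\bar e_{i+1}}$, and $d_i\in K_{\nu_i}$ depends only on the double coset. Push each $b_i$ across $e_{i+1}$. We get a conjugate
$$e_1c_1d_1\cdots e_rc_rd_r,\qquad c_i=b_{i-1}+a_i\in E_{e_i}.$$
For each edge $e$ ending at $\nu$, fix a homomorphism $\beta_e:E_e\to\mathbb Q$ which vanishes on $Z_{\bar e}$ and sends $f_\nu\in Z_e$ to $1$. If $Z_\nu=1$, take $\beta_e=0$. For each $i$, move $f_{\nu_i}^{k_i}$ from $c_i$ to $c_{i+1}$, where $k_i=\lfloor\beta_{e_i}(c_i)\rfloor$. This move does not alter $\beta_{e_{i+1}}(c_{i+1})$. For $i<r$ it preserves the element, and for $i=r$ it is a conjugation. Afterwards
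\begin{equation}\label{beta}
0\le\beta_{e_i}(c_i)<1\quad\text{for all } i.
\end{equation}
Call {\sl code} the sequence of triples $(e_i,c_i,\NF(d_i))$. Each triple is computed from a bounded number of neighbouring syllables, in time linear in their length. So the code and a conjugating element are obtained in time $O(n)$.

We claim that conjugate elements have the same code up to cyclic permutation. A conjugating element carries one axis to the other. After a cyclic permutation we may assume that it lies in the first edge group. By the normal form theorem, the two codes then have the same edges, and there are $z_i\in E_{e_i}$ such that
$$c'_id'_i=z_i^{-1}c_id_iz_{i+1}\quad\text{in } H_{\nu_i}.$$
Hence $d'_i=d_i$. The projection of $z_{i+1}$ to $K_{\nu_i}$ then lies in $P_{\bar e_{i+1}}\cap d_i^{-1}P_{e_i}d_i$. This group is trivial by fact (a), as the path is cyclically reduced. So for every $i$ we have $z_{i+1}\in Z_{\bar e_{i+1}}$, say $z_{i+1}=f_{\nu_i}^{m_i}$, with $m_i=0$ if $Z_{\nu_i}=1$. Therefore $c'_i=c_i-z_i+m_if_{\nu_i}$ and $\beta_{e_i}(c'_i)-\beta_{e_i}(c_i)=m_i$. By \eqref{beta} all the $m_i$ vanish, which proves the claim. Conjugacy is thus reduced to string matching, and the matching prefix provides the conjugating element.

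For (N), write a reduced path with $r\geq1$ as $d_0e_1c_1d_1\cdots e_rc_rd_r$. Here $d_0$ and $d_r$ are given by lemma \ref{double} for one-sided cosets, and \eqref{beta} is imposed for $i<r$ only. For two such expressions of the same element we have $d_0=d'_0=d_0z_1$, so $z_1=1$. The argument above gives $z_2=\dots=z_r=1$, so the two expressions agree. For $r=0$ use lemma \ref{nf} and the exponent of $f_\nu$.
\end{proof}

By a {\sl point} of $T$ we mean a vertex or the midpoint of an edge.

\begin{lem}\label{tree}
Let $H$ be of type I or II, and normal of finite index $m$ in a group $G$. Suppose that the action of $H$ on $T$ extends to $G$, and that the stabilizers $G_p$ of all points are fast. Then $G$ is fast.
\end{lem}

\begin{proof}
Properties (W) and (N) follow from lemmas \ref{index}, \ref{reduce} and \ref{code}. An element $u$ is hyperbolic exactly when $u^m$ is. For two hyperbolic elements, (C) follows from lemma \ref{code} and lemma \ref{index}(ii),(iii). It remains to treat elements which fix a point.

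Fix a finite set $\mathcal P$ of representatives of the $G$-orbits of points. The following two operations take linear time.

First, given a path leading to a point, we can find $x\in G$ and $p\in\mathcal P$ such that this point is $xp$. It suffices to close up the path by a fixed path and to multiply by a fixed element of $G$.

Second, a word known to represent an element of $G_p$ can be rewritten on generators of $G_p$. Multiply it by a fixed element of $G_p$ so that it lies in $H$. Then move the base vertex, along a fixed path, to $p$ or to an end of the edge containing $p$, and reduce. The result is a word in a vertex group. If $p$ is a midpoint, we express this word in the edge group as when closing a frame.

Let $u$ have finite order, a property which we test on a fixed power of $u$, by (F) in the $G_p$. Writing $u=hc$, with $h\in H$ and $c$ a coset representative, we get a path to $uo$. So we can compute the midpoint of $[o,uo]$, and conjugate $u$ into some $G_p$ with $p\in\mathcal P$. By (C) and (F) in $G_p$, we conjugate it further into a fixed finite set. This proves (F), and a table settles (C) for elements of finite order.

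Let $u$ have infinite order and fix a point. The subtree fixed by $u^m$ has diameter at most $2$. Let $p(u)$ be its centre. It is fixed by $u$, and $p(u^g)=g\,p(u)$ for $g\in G$. To compute it, conjugate $u^m$ to an element $w$ of a vertex group $H_\nu$. In type I the centre is $\nu$. In type II it is $\nu$ if $w\in Z_\nu$, since $w$ then fixes exactly the star of $\nu$. It is also $\nu$ if the projection of $w$ to $K_\nu$ is not conjugate into any $P_e$. In the remaining case $w$ fixes exactly one edge at $\nu$, which lemma \ref{parabolic} finds; we may assume $w\in E_e$. The centre is then the other end of this edge if $w\in Z_{\bar e}$, and its midpoint otherwise.

Two such elements $u,v$ can only be conjugate if $p(u)$ and $p(v)$ lie in the same orbit. In that case, conjugate them so that $p(u)=p(v)=p\in\mathcal P$. Every element conjugating $v$ to $u$ now lies in $G_p$, and (C) in $G_p$ concludes.
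\end{proof}

\section{Proof of the main result}

As in \cite{P2}, we begin by removing the boundary through doubling.

\begin{lem}\label{closed}
It suffices to prove theorem \ref{main} for groups containing the group of a closed 3-manifold with finite index.
\end{lem}

\begin{proof}
Let $M$ have non-empty boundary and let $2M$ be its double. Folding retracts $\pi_1(2M)$ onto $\pi_1(M)$. So elements of $\pi_1(M)$ which are conjugate in $\pi_1(2M)$ are conjugate in $\pi_1(M)$, by the image of the conjugating word.

It remains to see that if $\pi_1(2M)$ contains the Heisenberg group, so does $\pi_1(M)$. Every finite index subgroup of the Heisenberg group contains a copy of it, so we may assume that $M$ is orientable. Decompose $M$ along spheres and discs. Then $\pi_1(2M)$ is a free product of a free group, of groups of closed summands of $M$, and of groups of closed aspherical doubles. A Heisenberg subgroup is conjugate into one of these factors. In a factor of the last kind it would have finite index, both groups being groups of closed aspherical 3-manifolds. That double would then be a $Nil$ manifold. This is impossible, since $Nil$ manifolds have no orientation reversing involution \cite{Sc}.
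\end{proof}

\noindent{\bf Proof of theorem \ref{main}.} Let $G$ contain with finite index the group $H=\pi_1(N)$ of a closed 3-manifold $N$. We show that $G$ is fast. We may replace $N$ by a finite cover whenever we wish. So we assume that $N$ is orientable, and that $H$ is torsion-free and normal in $G$. For the standard consequences of geometrization used below we refer to \cite{AFW}.

\smallskip
{\sl Suppose first that $N$ is aspherical and geometric.} If $N$ is hyperbolic then so is $G$, and lemma \ref{rhfast} applies. If $N$ is Euclidean or $Nil$, lemma \ref{nil} applies, and if it is $Sol$, lemma \ref{sol} does. Otherwise we may assume that $N$ is an oriented circle bundle over a hyperbolic surface. The centre of $H$ is then infinite cyclic and normal in $G$, with hyperbolic quotient, and lemma \ref{seifert} applies.

\smallskip
{\sl Suppose next that $N$ is aspherical and not geometric.} After passing to a finite cover, each piece of the JSJ decomposition is either hyperbolic of finite volume, or a product $\Sigma\times S^1$ with $\Sigma$ an orientable surface with boundary and $\chi(\Sigma)<0$. For a hyperbolic piece let $K_\nu$ be its group and $Z_\nu=1$. For a product let $K_\nu=\pi_1(\Sigma)$ and $Z_\nu=\pi_1(S^1)$. In both cases $K_\nu$ is hyperbolic relative to its boundary subgroups. The fibres on the two sides of a JSJ torus are not parallel. So the JSJ graph of groups is of type II.

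The manifold $N$ is Haken. By Waldhausen's theorem and the uniqueness of the JSJ tori, each automorphism of $H$ is induced by a homeomorphism preserving the family of tori. It therefore gives an equivariant automorphism of $T$, which is unique because distinct vertices have distinct stabilizers. Thus $\operatorname{Aut}(H)$ acts on $T$, and so does $G$, extending the action of $H$.

We check that the stabilizers of points in $G$ are fast. The stabilizer of a midpoint is virtually $\Z^2$, and lemma \ref{nil} applies. At a product vertex, the centre $Z_\nu$ of $H_\nu$ is normal in $G_\nu$ with virtually free quotient, and lemma \ref{seifert} applies. At a hyperbolic vertex, Mostow--Prasad rigidity makes $G_\nu$ act on $\mathbb H^3$ as a lattice, with finite kernel. So $G_\nu$ is hyperbolic relative to its virtually abelian cusp subgroups, and lemma \ref{rhfast} applies. By lemma \ref{tree}, $G$ is fast.

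\smallskip
{\sl Consider finally the general case.} The group $G$ is finitely presented. By Dunwoody's theorem \cite{Du} it acts on a tree $T$, without inversion and with finite quotient, so that edge stabilizers are finite and vertex stabilizers are finite or one-ended. This splitting accounts for essential spheres and two-sided projective planes alike.

The subgroup $H$ acts with trivial edge stabilizers, so it is the free product of a free group and of its vertex groups $H_\nu$. Compare this with the Kneser--Milnor decomposition of $N$. By the uniqueness of the Grushko decomposition, each non-trivial $H_\nu$ is the group of a closed aspherical summand. The previous cases show that all the $H_\nu$ and $G_\nu$ are fast, finite groups being obviously so. The graph of groups of $H$ is therefore of type I, and lemma \ref{tree} concludes.\hfill$\square$\medskip

\noindent{\bf Proof of theorem \ref{length}.} The upper bounds follow from theorem \ref{main}, since a word is no longer than the time needed to write it.

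Suppose that $G$ contains a Heisenberg group $\langle a,b\rangle$, and let $z=[a,b]$. If $G$ is the group of a manifold with boundary, it suffices to bound lengths from below in the group of the double. So we may use the splitting over finite groups from the end of the previous proof. The one-ended group $\langle a,b\rangle$ fixes a vertex $\nu$, and has finite index in $G_\nu$, as in lemma \ref{closed}. It is undistorted in $G$ because the edge groups are finite.

The element $b$ fixes no other vertex. So $Z_G(b)\le G_\nu$, and $Z_G(b)$ contains $\langle b,z\rangle$ with finite index. The elements $b$ and $[a^n,b^n]b=z^{n^2}b$ have length $O(n)$. The elements conjugating the first to the second form the coset $a^{n^2}Z_G(b)$. Each of them is at bounded distance from $a^{n^2}\langle b,z\rangle$, whose elements have length at least $n^2$ on $\{a,b\}$. This gives the quadratic lower bound.\hfill$\square$\medskip

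\noindent{\bf Proof of theorem \ref{boundary}.} We use the doubling argument of \cite{P2}. Let $G=\pi_1(M)$. Two copies of $M$ glued along $F$ form a 3-manifold with group $G*_HG$. For $g$ in the first factor, let $\bar g$ be its copy in the second.

One has $g=\bar g$ exactly when $g\in H$. If $g$ is conjugate in $G$ to some $h\in H$, then both $g$ and $\bar g$ are conjugate to $h$. If not, each of $g,\bar g$ fixes a single vertex of the Bass--Serre tree of the amalgam. These vertices lie in different orbits, so $g$ and $\bar g$ are not conjugate. Theorem \ref{main} in $G*_HG$ therefore answers both questions in linear time.\hfill$\square$

\end{document}
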